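\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bb}{\mathsf b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\proj}{proj}

\title[Singular solutions near the Laplacian]{Singular solutions to fully nonlinear elliptic equations arbitrarily close to the Laplacian}
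\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no bound on the ellipticity ratio, other than $\Lambda/\lambda=1$, makes viscosity solutions of $F(D^2u)=0$ classical in all dimensions. Given $\delta>0$, we find a dimension $n$ and a smooth operator with $(1-\delta)I\le DF\le(1+\delta)I$ having a solution that is not twice differentiable at an interior critical point. With the same ellipticity constants, we also find an equation with a solution that is not $C^{1,\alpha}$ for some $\alpha<1$. Hence the Cordes--Nirenberg theory of fully nonlinear equations has no dimension-free version.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the smoothness of viscosity solutions to
\begin{equation}\label{main}
F(D^2u)=0\quad\text{in }B_1\subset\R^n,
\end{equation}
where $F$ is uniformly elliptic with constants $0<\lambda\le\Lambda$. Solutions are of class $C^{1,\alpha}$ for all $\alpha$ below a universal exponent $\alpha_*(n,\lambda,\Lambda)\in(0,1]$, see \cite{CC}.

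The regularity of \eqref{main} limits every theory built on it by perturbation, starting with \cite{Caff}. For instance, Nascimento, S\'a, Sobral and Teixeira \cite{NSST} show that solutions of $F(x,D^2u)=f(x,u,Du)$ gain smoothness on the set $\{u=|Du|=0\}$ when $f$ decays there. However fast the decay, their first order estimate stops at $\alpha_*$, and their second order estimates assume that \eqref{main} has a $C^{2,\beta}$ theory. One would like to know for which operators these restrictions are real.

There are three classical conditions under which solutions of \eqref{main} are $C^{2,\beta}$. The first is $n=2$, by Nirenberg's theorem \cite{N}. The second is convexity or concavity of $F$, by the theorem of Evans and Krylov \cite{E,K}. The third is a pinching condition,
\begin{equation}\label{pinch}
\Lambda/\lambda\le1+\delta(n),
\end{equation}
which goes back to the linear estimates of Cordes \cite{Cor} and Nirenberg; see \cite{BW,dSS,G} for nonlinear versions. The condition of Cordes corresponds to $\delta(n)$ of order $n^{-1/2}$.

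Without such conditions singularities occur. Nadirashvili and Vl\u{a}du\c{t} found the first one in dimension twelve \cite{NV1}. The dimension was lowered to five in \cite{NTV,NV2}, and recently to four by Kim \cite{Kim}. Chu \cite{Chu} has produced an infinite family of examples from Jordan algebras. These works start from an explicit function and then build an equation around it, and the ellipticity constants they provide are large. The bound in \cite{NV1} is $10^8$, and the ratio in \cite{Chu} grows faster than the dimension. They leave open the possibility that $\delta(n)$ in \eqref{pinch} can be replaced by an absolute constant.

We show that it cannot. \emph{Whenever $\Lambda>\lambda$, equation \eqref{main} has nonclassical solutions, and $\alpha_*(n,\lambda,\Lambda)<1$, in all sufficiently high dimensions.} To our knowledge these are the first singular solutions with ellipticity ratio close to one. The singular point is a vanishing critical point and the source term is zero. Thus no dimension-free pinching removes either of the restrictions in \cite{NSST} mentioned above.

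Our solutions are not explicit. We look for them in the form $u(y)=|y|^2\psi(q(y)/|y|^2)$, where $q\colon\R^n\to\R^m$ is a quadratic map, $m$ is fixed and $n\to\infty$. The equation for $\psi$ is then a first order Hamilton--Jacobi equation with a viscosity term of size $1/n$. The first order equation has piecewise affine solutions. Each kink of such a solution sends an exponentially small tail into the adjacent affine pieces, and the solution survives the viscosity if the tails balance in every piece.

The balancing law is the heart of the matter. If the viscosity term had constant coefficients, the law would say that the slope of each piece is an average of neighboring slopes, and an extreme slope would violate it. The actual viscosity term is invariant under the isometries of hyperbolic space, and this introduces a small defect in the law. We construct a finite configuration, modeled on a high-dimensional cube, in which that defect supports all the extreme slopes.

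Several ingredients come from elsewhere. The map $q$ is that of a Clifford system \cite{FKM,R}. Exponentially small interactions are familiar from metastability for small noise and for viscous shocks \cite{FW,KK}, and balancing conditions from gluing constructions. The set system in Appendix~\ref{appB} is due to Kautz and Singleton \cite{KS}. In Section~\ref{sec:C11} we lower the homogeneity by adding a large quadratic form which the operator does not see; this device appears in \cite[Remark 4.3]{Kim}.

Section~\ref{sec:main} states the results and reduces the equation to the unit ball of $\R^m$. Section~\ref{sec:conf} builds the balanced configuration. Section~\ref{sec:C2} turns it into a solution that is not $C^2$, and Section~\ref{sec:C11} deforms that solution into one with unbounded Hessian. Two elementary lemmas are proved in the appendices.

\section{Hypotheses and main results}\label{sec:main}

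\subsection{Preliminary definitions}

An operator $F\colon\Sym(n)\to\R$ is $(\lambda,\Lambda)$-elliptic if
\[
\lambda\Tr X\le F(M+X)-F(M)\le\Lambda\Tr X\quad\text{for all }M\text{ and all }X\ge0 .
\]
Let $\|X\|_1$ be the sum of the absolute values of the eigenvalues of $X$. Then $F$ is $(1-\delta,1+\delta)$-elliptic if and only if
\begin{equation}\label{near}
|F(M)-F(M')-\Tr(M-M')|\le\delta\|M-M'\|_1\quad\text{for all }M,M'.
\end{equation}
Viscosity solutions are understood as in \cite{CC}. We let $\alpha_*(n,\lambda,\Lambda)$ be the supremum of the exponents $\alpha\in(0,1)$ for which all $(\lambda,\Lambda)$-elliptic equations \eqref{main} with $F(0)=0$ have an interior $C^{1,\alpha}$ estimate.

\begin{definition}
The critical ratio $K_n$ is the supremum of the numbers $K\ge1$ such that, for every $(1,K)$-elliptic $F$ on $\Sym(n)$, all viscosity solutions of \eqref{main} are $C^2$.
\end{definition}

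By \eqref{pinch}, $K_n>1$ for every $n$.

\subsection{Results}

\begin{theorem}\label{thm1}
For every $\delta\in(0,1)$ there are $n\in\mathbb N$, an operator $F\in C^\infty(\Sym(n))$ with
\[
F(0)=0,\qquad(1-\delta)I\le DF\le(1+\delta)I,
\]
and a viscosity solution $u\in C^{1,1}(\R^n)\cap C^\infty(\R^n\setminus\{0\})$ of $F(D^2u)=0$ that is homogeneous of degree two and is not twice differentiable at the origin.
\end{theorem}

The second theorem shows that quadratic growth at a vanishing critical point may fail as well.

\begin{theorem}\label{thm2}
For every $\delta\in(0,1)$ there are $n\in\mathbb N$ and $\alpha_0\in(0,1)$ with the following property. For each $\alpha\in(\alpha_0,1)$ there is a positively one-homogeneous, $(1-\delta,1+\delta)$-elliptic operator $F$ such that $F(D^2u)=0$ has a nonzero viscosity solution in $\R^n$ that is homogeneous of degree $1+\alpha$.
\end{theorem}

A solution in $\R^n$ is also a solution in $\R^{n+k}$, once the Laplacian in the new variables is added to the operator. Therefore:

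\begin{corollary}
We have $\lim_{n\to\infty}K_n=1$. Moreover, if $\Lambda>\lambda$, then $\alpha_*(n,\lambda,\Lambda)<1$ for all sufficiently large $n$.
\end{corollary}

\begin{remark}
The dimension given by the proof is very large, and we do not track it. We do not determine the rate at which $K_n\to1$.
\end{remark}

\subsection{Reduction and invariance properties}\label{sec:red}

Fix $m\ge2$, and let $n$ be a large multiple of $2^m$. There are matrices $P_1,\dots,P_m\in\Sym(n)$ with
\[
P_iP_j+P_jP_i=2\delta_{ij}I .
\]
On $(\R^2)^{\otimes m}$ one can take $P_i=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)^{\otimes(i-1)}\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\otimes I^{\otimes(m-i)}$, and then form direct sums. We have $\Tr P_i=0$ and $\Tr(P_iP_j)=n\delta_{ij}$. Write
\[
P(v)=\sum v_iP_i,\qquad A_v=I+P(v),\qquad q(y)=(P_iy\cdot y)_{i=1}^m,\qquad N=\frac n2 .
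\]
As $P(v)^2=|v|^2I$, the eigenvalues of $A_v$ are $1\pm|v|$, and $|q(y)|\le|y|^2$.

Let $\Sph$ be the unit sphere of $\R^n$ and $\BB$ the open unit ball of $\R^m$. For $y\in\Sph$ and $x=q(y)$, the vectors $\zeta_i=P_iy-x_iy$ are half the tangential gradients of the $q_i$. Their Gram matrix is $I-x\otimes x$, so $q|_\Sph$ is a submersion over $\BB$. If $|e|=1$, then $q(y)=e$ means $P(e)y=y$. Given two such points $y_1,y_2$, choose $y'\in\Sph$ with $P(e)y'=-y'$ and orthogonal to all $P_iy_1$ and $P_iy_2$. Then $q(y_k\cos t+y'\sin t)=e\cos2t$ for $k=1,2$. Hence $q(\Sph)=\overline\BB$, and a continuous function on $\Sph$ that is constant on the fibers over $\BB$ equals $\psi\circ q$ for some $\psi\in C(\overline\BB)$. We call such functions \emph{basic}, and we call $\psi$ the \emph{profile} of
\[
u(y)=|y|^2\psi\big(q(y)/|y|^2\big).
\]
In $\BB$ the profile is as smooth as $u$. Define
\[
\cD\psi=\frac1N\sum_{i,j}(\delta_{ij}-x_ix_j)\psi_{ij},\qquad
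\cL_v\psi=(1-v\cdot x)\cD\psi+(v-x)\cdot D\psi+\psi,
\]
and $\cL=\cL_0$. Note that $\cL_v\ell=\ell(v)$ if $\ell$ is affine.

\begin{lemma}\label{lem:red}
If $u$ has a $C^2$ profile $\psi$, $y\in\Sph$ and $x=q(y)\in\BB$, then
\begin{equation}\label{hess}
D^2u=2(\psi-x\cdot D\psi)I+2P(D\psi)+4\sum\psi_{ij}\,\zeta_i\otimes\zeta_j
\end{equation}
and
\begin{equation}\label{red}
\frac1{2n}\Tr(A_vD^2u)=\cL_v\psi=(1-v\cdot x)\frac{\Delta u}{2n}+\frac12Du\cdot P(v)y .
\end{equation}
\end{lemma}

\begin{proof}
The chain rule gives \eqref{hess} and $Du=2(\psi-x\cdot D\psi)y+2P(D\psi)y$. From
\begin{equation}\label{triple}
P_iP(v)P_j+P_jP(v)P_i=2v_iP_j+2v_jP_i-2\delta_{ij}P(v)
\end{equation}
we get $A_v\zeta_i\cdot\zeta_j=(1-v\cdot x)(\delta_{ij}-x_ix_j)$. This proves the first equality in \eqref{red}. The second follows from the case $v=0$ and the formula for $Du$.
\end{proof}

For $v\in\BB$, let $x_\parallel$ and $x_\perp$ be the components of $x$ parallel and orthogonal to $v$, and set
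\[
\bb_v(x)=\frac{v+x_\parallel+\sqrt{1-|v|^2}\,x_\perp}{1+v\cdot x},\qquad
\psi^v(x)=(1+v\cdot x)\,\psi(\bb_v(x)).
\]
The map $\bb_v$ is a diffeomorphism of $\overline\BB$ sending $0$ to $v$. It is an isometry of $\BB$, viewed as the Klein model of hyperbolic space. The anticommutation relations give
\[
A_v^{1/2}A_zA_v^{1/2}=(1+v\cdot z)A_{\bb_v(z)} .
\]
Consequently $u\circ A_v^{1/2}$ has profile $\psi^v$, and \eqref{red} yields
\begin{equation}\label{cov}
\cL_z\psi^v=(1+v\cdot z)\,(\cL_{\bb_v(z)}\psi)\circ\bb_v .
\end{equation}

On affine functions we use the Lorentz product $\langle\ell,\ell'\rangle=D\ell\cdot D\ell'-\ell(0)\ell'(0)$, and we write $\|\ell\|=\langle\ell,\ell\rangle^{1/2}$ when $\langle\ell,\ell\rangle>0$. With $E_v(x)=1-v\cdot x$ we have $\langle\ell,E_v\rangle=-\ell(v)$. The function $\ell^v$ is affine, and
\[
\ell^v(0)=\ell(v),\qquad\langle\ell^v,\ell^v\rangle=(1-|v|^2)\langle\ell,\ell\rangle,\qquad(E_v)^v=1-|v|^2 .
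\]
For $\varrho>0$, let $\mathbf B(v,\varrho)=\bb_v(\overline B_\tau)$, where $\tau^2/(1-\tau^2)=\varrho^2/(1-|v|^2)$. These are the closed hyperbolic balls centered at $v$. By the identities above,
\begin{equation}\label{tangent}
\begin{aligned}
|\ell(v)|=\varrho\|\ell\|\quad&\Longrightarrow\quad\{\ell=0\}\text{ is tangent to }\mathbf B(v,\varrho),\\
|\ell(v)|>\varrho|D\ell|\quad&\Longrightarrow\quad\ell\text{ has no zero in }\mathbf B(v,\varrho).
\end{aligned}
\end{equation}

\section{Balanced configurations}\label{sec:conf}

Let $\cJ$ be a finite set partitioned into \emph{rows}; we write $k\sim j$ when $k$ and $j$ lie in the same row. Given affine functions $\ell_j$ on $\R^m$, put
\[
U=\max_{\text{rows }\mathsf r}\ \min_{k\in\mathsf r}\ell_k .
\]
When $j$ is fixed, we set $s_k=-1$ if $k\sim j$ and $s_k=1$ otherwise.

\begin{definition}\label{def:bal}
A family $(\ell_j,v_j)_{j\in\cJ}$ with $v_j\in\BB$ is \emph{balanced} if for each $j$ there are a nonempty set $W_j\subset\cJ\setminus\{j\}$ and a ball $\mathbf B_j=\mathbf B(v_j,\varrho_j)$ such that:
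\begin{enumerate}[label=\rm(B\arabic*)]
\item $s_k(\ell_k-\ell_j)(v_j)<0$ for all $k\ne j$;
\item the hyperplanes $\{\ell_k=\ell_j\}$, $k\in W_j$, are tangent to $\mathbf B_j$, and in a neighborhood of $\mathbf B_j$
\[
U-\ell_j=\sum_{k\in W_j}s_k\big(s_k(\ell_k-\ell_j)\big)_+;
\]
\item the functions $\ell_k-\ell_j$, $k\in W_j$, are linearly independent, and some combination of them with positive coefficients is a multiple of $E_{v_j}$.
\end{enumerate}
\end{definition}

By the independence in (B3), the points of tangency in (B2) are distinct.

\begin{proposition}\label{prop:conf}
For every $\varepsilon\in(0,1/100]$ there are $m$ and a balanced configuration in $\R^m$ with $|v_j|\le4\varepsilon$ for all $j$.
\end{proposition}

The rest of this section is the proof. The function $U$ will be a small perturbation of $\sum|x_i|$, with one row for each orthant. The points $v_j$ are very close to many coordinate hyperplanes. For this reason each row contains one function, its \emph{shield}, whose purpose is to keep the row from attaining the maximum where it is not wanted.

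\subsection{Construction}

Set
\[
T=\lceil100\varepsilon^{-4}\rceil,\qquad L=64(T+4),\qquad r=\frac{\varepsilon^2}{100L},
\]
and fix $H\ge16$ with $rL(H/4-17)>8(2\sqrt T+1)$. Let $J$ be a large integer and $d=1/(\varepsilon\sqrt J)$. In this section $o(1)$ refers to $J\to\infty$ and is uniform in all indices.

The coordinates of $\R^m$ are indexed by a disjoint union $I_0\cup I_1$. The set $I_0$ has $4J$ elements and is partitioned into a family $\cQ$ of $J$ quadruples. Lemma~\ref{lem:code} provides a set $I_1$ with $\#I_1=O(\sqrt J)$ and, for each sign vector $p\in\{\pm1\}^m$, a set $\Pi(p)\subset I_1$ of $L$ elements. This set depends only on $p|_{I_0}$, and
\begin{equation}\label{code}
\#\big(\Pi(p)\cap\Pi(p')\big)\le L/32\quad\text{if }\ 1\le\#\{i\in I_0:p_i\ne p_i'\}\le T+4 .
\end{equation}

There is one row for each $p$. It consists of an index denoted by $p$ and of the indices $(p,\pi)$ with $\pi\in\cQ\cup\{\Pi(p)\}$. The shield is $(p,\Pi(p))$. Let $p_\pi$ be the vector equal to $p$ on $\pi$ and to zero elsewhere. Define $\bar v=\bar v_{p,\pi}$ by
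\[
p_i\bar v_i=\begin{cases}
0,&i\in\pi,\\
\varepsilon^2d,&i\in I_0\setminus\pi,\\
2d,&\pi\in\cQ\text{ and }i\in\Pi(p')\text{ for some }p'\text{ equal to }p\text{ off }\pi,\\
Hd,&\text{for all other }i\in I_1 .
\end{cases}
\]
The vector $\bar v$ does not depend on $p|_\pi$, and $|\bar v|^2=4\varepsilon^2+o(1)$. Put $\mu_\pi=2d$ for $\pi\in\cQ$, and $\mu_\pi=8(L-\sqrt L)d$ for $\pi=\Pi(p)$. The affine functions are
\[
\ell_p=p\cdot x,\qquad\ell_{p,\pi}=\ell_p+rf_{p,\pi},\qquad f_{p,\pi}=\mu_\pi E_{\bar v}-p_\pi\cdot x .
\]
Observe that $\|f_{p,\pi}\|^2=\#\pi-\mu_\pi^2(1-|\bar v|^2)=\#\pi+o(1)$.

\smallskip\noindent\emph{The indices $j=(p,\pi)$.} Set
\[
\varrho_j=\frac{\mu_\pi(1-|\bar v|^2)}{\#\pi-\|f_{p,\pi}\|},\qquad v_j=\bar v+\varrho_jp_\pi .
\]
Then $\varrho_j=(1-4\varepsilon^2+o(1))d$ if $\pi\in\cQ$, and $\varrho_j=(1-4\varepsilon^2+o(1))8d$ for the shield. In both cases
\begin{equation}\label{own}
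f_{p,\pi}(v_j)=-\varrho_j\|f_{p,\pi}\| .
\end{equation}
Let $p^i$ be $p$ with the $i$th sign reversed, and let $W_j$ consist of $p$ and of $(p^i,\pi)$ for $i\in\pi$. The corresponding differences $\ell_k-\ell_j$ are
\[
-rf_{p,\pi}\qquad\text{and}\qquad-2(1-r)p_ix_i,\quad i\in\pi .
\]
They are independent, and their zero sets are tangent to $\mathbf B_j$ by \eqref{tangent}. Since $\mu_\pi\varrho_j<1$, the identity
\[
-f_{p,\pi}-(1-\mu_\pi\varrho_j)\sum_{i\in\pi}p_ix_i=-\mu_\pi E_{v_j}
\]
proves (B3).

\smallskip\noindent\emph{The indices $j=p$.} Let $W_p=\{(p,\pi):\pi\in\cQ\}$. For distinct $\pi,\pi'\in\cQ$,
\[
\langle f_{p,\pi},f_{p,\pi'}\rangle=16\varepsilon^2d^2+4d^2\big(4\varepsilon^2-1+o(1)\big)=-\frac{\beta+o(1)}J,\qquad\beta=\frac4{\varepsilon^2}-32>4 .
\]
So the Gram matrix is $G=4I-\frac\beta J\mathbf 1\otimes\mathbf 1+o(1)$, with the error measured as an operator on $\ell^\infty$. The leading part has an inverse bounded on $\ell^\infty$ uniformly in $J$, and it maps $\mathbf 1$ to $(4-\beta)\mathbf 1$. Hence $G$ is invertible, the $f_{p,\pi}$ are independent, and the solution of $Gt=-(\|f_{p,\pi}\|)_{\pi\in\cQ}$ satisfies $t_\pi=(2+o(1))/(\beta-4)>0$. Set
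\[
\theta_\pi=\frac{t_\pi}{\sum t_{\pi'}}=\frac{1+o(1)}J,\qquad v_p=\sum_{\pi\in\cQ}\theta_\pi\Big(\bar v_{p,\pi}+\frac{p_\pi}{2d}\Big).
\]
Then $\sum\theta_\pi f_{p,\pi}=2dE_{v_p}$, which is (B3). Moreover
\[
f_{p,\pi}(v_p)=-\langle f_{p,\pi},E_{v_p}\rangle=\varrho_p\|f_{p,\pi}\|,\qquad\varrho_p\coloneqq\frac1{2d\sum t_{\pi'}}=(1-9\varepsilon^2+o(1))d,
\]
so the $J$ hyperplanes are tangent to $\mathbf B_p$. Since $1/(dJ)=\varepsilon^2d$, the $I_0$-coordinates of $v_p$ have size $(\frac32+o(1))\varepsilon^2d$. Thus $|v_p|=3\varepsilon+o(1)$.

\subsection{Verification}

It remains to prove (B1) and the formula in (B2). Fix $j$ in the row $p$ and write $v=v_j$, $\varrho=\varrho_j$. Let $\pi$ be the set with $j=(p,\pi)$, or $\pi=\emptyset$ if $j=p$. For large $J$ we have $|v|\le4\varepsilon$ and $p_iv_i\ge\varepsilon^2d$ for all $i$. Also $\varrho\le d$, except for the shield, where $\varrho\le8d$. Finally,
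\begin{equation}\label{small}
0\le(\ell_p-\ell_j)(v)\le rLd=\varepsilon^2d/100,\qquad|D\ell_k-p'|\le1/100
\end{equation}
for every $k$ in a row $p'$.

If $|x|\le4\varepsilon$, then $|E_{\bar v}(x)-1|\le10^{-3}$ for each of the vectors $\bar v$. Hence, for such $x$ and any $p'$,
\begin{equation}\label{inactive}
\begin{aligned}
f_{p',\pi'}(x)&\ge1.9\,d&&\text{if }\pi'\in\cQ\text{ and }|x_i|\le\varepsilon^2d\text{ on }\pi',\\
f_{p',\Pi(p')}(x)&\ge5Ld&&\text{if }|x_i|\le2d\text{ on }\Pi(p').
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 1: if $k\sim j$ and $k\notin W_j\cup\{j\}$, then $\ell_k>\ell_j$ on $\mathbf B_j$.}
We apply \eqref{tangent} to $\ell=(\ell_k-\ell_j)/r$, using \eqref{own} and \eqref{inactive}. If $k$ is the shield, then $\ell(v)\ge5Ld$ and $|D\ell|\le2\sqrt L$. If $j$ and $k$ both come from quadruples, then $\ell(v)\ge3.8\,d$ and $|D\ell|\le3$. If $j$ is the shield, then
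\[
\ell(v)\ge1.9\,d+\varrho\|f_{p,\pi}\|,\qquad|D\ell|\le\sqrt{L+4}+o(1)\le\|f_{p,\pi}\|+1/10 .
\]
In each case $\ell(v)>\varrho|D\ell|$. Together with the signs already computed for $k\in W_j$, this also proves (B1) for $k\sim j$.

\smallskip\noindent\emph{Step 2: \textup{(B1)} for $k\not\sim j$.}
Let $p'\ne p$ and $\cI=\{i:p_i'\ne p_i\}$. We have $\ell_{p'}(v)=\ell_p(v)-2\sum_\cI|v_i|$ and, comparing coordinate by coordinate,
\begin{equation}\label{other}
\ell_{p',\pi'}(v)\le\ell_p(v)+16rLd-\sum_{i\in\cI}|v_i|-r\sum_{i\in\pi'}|v_i| .
\end{equation}
Since $17rL<\varepsilon^2$, all these values are smaller than $\ell_j(v)$, by \eqref{small}.

\smallskip\noindent\emph{Step 3: if the row $p'\ne p$ does not meet $W_j$, one of its functions is smaller than $\ell_j$ on $\mathbf B_j$.}
By \eqref{small},
\begin{equation}\label{ratio}
\frac{(\ell_j-\ell_{p'})(v)}{|D(\ell_j-\ell_{p'})|}\ge\frac{0.9}{\sqrt{\#\cI}}\sum_{i\in\cI}|v_i| .
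\end{equation}
Suppose first that $\cI\subset\pi\cup I_1$. We have $|v_i|=\varrho$ on $\pi$ and $|v_i|\ge2\varrho$ on $I_1\setminus\pi$. The case of a single $i\in\pi$ is excluded, so \eqref{ratio} is at least $0.9\sqrt2\,\varrho>\varrho$. Next, if $\#\cI>T$, then \eqref{ratio} is at least $0.9\,\varepsilon^2d\sqrt T\ge9d>\varrho$.

In the remaining case, $\#\cI\le T$ and $\cI$ meets $I_0\setminus\pi$. We claim that
\[
\sum_{i\in\Pi(p')}|v_i|\ge LHd/4 .
\]
If $\pi\in\cQ$, apply \eqref{code} to $p'$ and each of the sixteen sign vectors equal to $p$ off $\pi$. It follows that $|v_i|=Hd$ on at least half of $\Pi(p')$. If $j$ is the shield, one application of \eqref{code} gives the same. If $j=p$, the $I_1$-coordinates of $v$ are averages of those of the $\bar v_{p,\pi'}$, and the first argument applies to all $\pi'\in\cQ$ but at most one. The claim follows. For the shield $k$ of the row $p'$, \eqref{other} now gives
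\[
(\ell_j-\ell_k)(v)\ge rLd\,(H/4-17)>8d\,(2\sqrt T+1)\ge\varrho|D(\ell_j-\ell_k)| .
\]

\smallskip\noindent\emph{Step 4: if $k=(p^i,\pi)\in W_j$, then at its point of tangency $\ell_k$ is strictly smaller than the other functions of its row.}
The reflection in $\{x_i=0\}$ is a hyperbolic isometry, and geodesics are straight segments. So the point of tangency $x^*$ is obtained from $v$ by replacing $v_i$ with zero. By \eqref{own},
\[
f_{p^i,\pi}(x^*)=f_{p,\pi}(x^*)=\varrho(1-\|f_{p,\pi}\|)<0 .
\]
The other functions $f_{p^i,\pi'}$ are positive at $x^*$, by \eqref{inactive} and the definition of $\bar v$.

\smallskip
By Steps 1 and 3, $U=\ell_j$ near each point of $\mathbf B_j$ that is not a point of tangency. By Steps 1, 3 and 4, near the point of tangency of $k\in W_j$ we have $U=\min\{\ell_j,\ell_k\}$ if $k\sim j$, and $U=\max\{\ell_j,\ell_k\}$ otherwise. This is (B2), and Proposition~\ref{prop:conf} is proved. \qed

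\section{Failure of $C^2$ regularity}\label{sec:C2}

Fix a balanced configuration with $|v_j|\le\delta/2$. From now on $m$ is fixed, and $c,C$ denote positive constants depending only on the configuration. We use three small parameters and the large parameter $N=n/2$, chosen in the order
\[
\eta,\qquad\sigma,\qquad\omega,\qquad N .
\]
Each choice may depend on the preceding ones, and $o(1)$ now refers to $N\to\infty$.

\subsection{The operator}

The coefficients of the operator have to be adjusted slightly. They depend on unknown vectors $z_j\in\R^m$ with $|z_j|\le2\eta$. Put $v_j'=\bb_{v_j}(z_j)$ and
\[
A_j=(1+v_j\cdot z_j)A_{v_j'},\qquad\cL_j=(1+v_j\cdot z_j)\cL_{v_j'},
\]
\[
\bb_j=\bb_{v_j}\circ\bb_{z_j},\qquad\psi^{[j]}=(\psi^{v_j})^{z_j}.
\]
For small $\eta$ we have $(1-\delta)I\le A_j\le(1+\delta)I$. By \eqref{cov},
\begin{equation}\label{frame}
(\cL_j\psi)\circ\bb_j=\cL\psi^{[j]} .
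\end{equation}

Let $t^j\in\R^\cJ$ be the constant vector with entries $t^j_k=\cL_k(\ell_j-\ell_k)$. By (B1) there is $\gamma>0$, independent of small $\eta$, such that
\[
t^j_j=0,\qquad t^j_k\ge\gamma\quad(k\sim j,\ k\ne j),\qquad t^j_k\le-\gamma\quad(k\not\sim j).
\]
Fix $\lambda_*\in(0,1/2)$ with $\lambda_*|t^j-t^k|_\infty\le\gamma/8$ for all $j,k$. Let $\Phi$ be the convolution of $\Phi_0(t)=\max_{\mathsf r}\min_{k\in\mathsf r}t_k$ with an even mollifier supported in $\{|t|_\infty\le\gamma\lambda_*/4\}$. Then $D\Phi$ is everywhere a probability vector, and
\begin{equation}\label{Phi}
|\Phi-\Phi_0|\le\gamma\lambda_*/4,\qquad\Phi(t)=t_j\quad\text{if }|t-t^j|_\infty\le\gamma/4 .
\end{equation}
Define
\begin{equation}\label{defF}
F(M)=2n\,\Phi\Big(\big(\tfrac1{2n}\Tr(A_kM)-\cL_k\ell_k\big)_{k\in\cJ}\Big).
\end{equation}
This operator is smooth, and $DF$ is a convex combination of the $A_k$. By \eqref{red}, if $u$ has profile $\psi$, then $F(D^2u)=2n\,\cF[\psi]$, where
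\[
\cF[\psi]=\Phi(t[\psi]),\qquad t[\psi]=\big(\cL_k(\psi-\ell_k)\big)_{k\in\cJ}.
\]

We next record what (B2) says in the coordinates given by $\bb_j$. Fix $j$ and omit it from the notation. Write $\mathbf B_j=\bb_{v_j}(\overline B_\tau)$ and, for $k\in W_j$,
\[
(\ell_k-\ell_j)^{[j]}=s_kc_k(\nu_k\cdot x-\tau_k),\qquad c_k>0,\quad|\nu_k|=1 .
\]
These quantities depend smoothly on $z_j$, and $\tau_k=\tau$ when $z_j=0$. Let $b$ be $1/20$ of the smallest of the radii $\tau$, over all $j$. The balls $\mathbf B_j$ have disjoint interiors, because $U=\ell_j$ on $\mathbf B_j$. Hence there is $\kappa>0$ such that, for small $\eta$ and every $j$:
\begin{enumerate}[label=(\roman*)]
\item $\kappa\le\tau/4$, $\tau+2\kappa<1$ and $|\tau_k-\tau|\le\kappa/4$;
\item $(U-\ell_j)^{[j]}=\sum_{k\in W_j}s_kc_k(\nu_k\cdot x-\tau_k)_+$ in $B_{\tau+2\kappa}$;
\item each $x\in B_{\tau+2\kappa}$ satisfies $\nu_k\cdot x\ge\tau_k-\kappa$ for at most one $k\in W_j$;
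\item $\bb_j(B_{\tau+2\kappa})$ is disjoint from $\bb_i(B_{2b})$ for $i\ne j$.
\end{enumerate}
We shall measure the solution on the sphere of radius
\[
R=R_j=\min_{k\in W_j}\tau_k-\sigma .
\]

\subsection{A penalized problem}

The zeroth order term of $\cL$ has the wrong sign for the maximum principle. We correct this near the points $v_j$. Fix a smooth radial function $0\le\chi\le1$, equal to one in $B_b$ and supported in $B_{2b}$, and set
\[
\cK=\cL-2\chi,\qquad\vartheta(x)=|x|^2+b^2/2 .
\]
Since $\cL\vartheta=b^2/2-|x|^2+O(1/N)$, for large $N$
\begin{equation}\label{theta}
\cK\vartheta\le-b^2/4\quad\text{in }\overline\BB .
\end{equation}

For $h\in C(\partial B_R)$, let $\mathcal E_Rh$ be the solution of $\cL g=0$ obtained by separation of variables, \emph{after discarding the spherical harmonics of degree one of $h$}. Lemma~\ref{lem:ext} shows that
\begin{equation}\label{ext}
\sup_{B_{3b}}|\mathcal E_Rh|\le e^{-c_1N}\sup|h|,
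\end{equation}
where $c_1>0$ depends only on $m$ and $b$. Given a continuous profile $\psi$, put
\[
w_j=(\psi-\ell_j)^{[j]},\qquad g_j=\mathcal E_{R_j}w_j,\qquad\cM_j=\int_{\partial B_{R_j}}w_j\,\frac x{|x|},
\]
and
\[
\cP[\psi]=\sum_j\big(2\chi\,(w_j-g_j)\big)\circ\bb_j^{-1}.
\]
We will solve $\cF[\psi]=\cP[\psi]$ and then show that the right-hand side vanishes when all the moments $\cM_j$ do.

\begin{proposition}\label{prop:pen}
Let $Z_j\subset\overline B_{2\eta}$ be nonempty compact convex sets, and let $G_j$ be linear maps of $\R^m$. For small $\omega$ and large $N$, there are $z_j\in Z_j$ and a function $u\in C^2(\R^n\setminus\{0\})$ with profile $\psi$ such that
\[
\cF[\psi]=\cP[\psi],\qquad|\psi-U|\le C\omega,\qquad z_j=\proj_{Z_j}(z_j-G_j\cM_j)\quad\text{for all }j .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: barriers.} In this step $z$ is fixed, and the $g_j$ in $\cP$ are frozen: they are arbitrary functions with $|g_j|\le Ce^{-c_1N}$. Define $\Theta_k>0$ by $\Theta_k^{[k]}=\vartheta$. For a set $S$ containing one index from each row, and for a row $\mathsf r$, put
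\[
\overline\psi_S=\omega^2\log\sum_{k\in S}e^{(\ell_k+\omega\Theta_k)/\omega^2},\qquad
\underline\psi_{\mathsf r}=-\omega^2\log\sum_{k\in\mathsf r}e^{-(\ell_k-\omega\Theta_k)/\omega^2}.
\]
Let $\overline\psi=\min_S\overline\psi_S$ and $\underline\psi=\max_{\mathsf r}\underline\psi_{\mathsf r}$. Since $U=\min_S\max_{k\in S}\ell_k$,
\[
U-C\omega\le\underline\psi\le U\le\overline\psi\le U+C\omega .
\]
We claim that on $\overline\BB$
\begin{equation}\label{barriers}
\cF[\overline\psi_S]<\cP[\overline\psi_S],\qquad\cF[\underline\psi_{\mathsf r}]>\cP[\underline\psi_{\mathsf r}] .
\end{equation}

At a given point, let $(\lambda_k)_{k\in S}$ be the probability vector proportional to the exponentials in $\overline\psi_S$. The gradient of $\overline\psi_S$ is the $\lambda$-average of the gradients of $\ell_k+\omega\Theta_k$. Its value is the $\lambda$-average of their values, up to $O(\omega^2)$. All second order terms are $o(1)$. Hence
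\[
t_i[\overline\psi_S]=\sum_{k\in S}\lambda_k\big(t^k_i+\omega\cL_i\Theta_k\big)+O(\omega^2)+o(1).
\]
On $\bb_i(B_{2b})$ we have $\overline\psi_S\ge U=\ell_i$, so each term of $\cP[\overline\psi_S]$ is at least $-o(1)$.

Suppose that all $\lambda_k\le1-\lambda_*$. Then $t_i\le-\gamma\lambda_*+C\omega$ for every $i\in S$. As $\Phi_0(t)\le\max_{i\in S}t_i$, we get $\cF[\overline\psi_S]\le-\gamma\lambda_*/2$, which suffices.

Otherwise $\lambda_j>1-\lambda_*$ for some $j\in S$. Then $|t-t^j|_\infty\le\gamma/4$, so by \eqref{Phi}
\[
\cF[\overline\psi_S]=t_j\le-(\gamma-C\omega)(1-\lambda_j)+\omega\cL_j\Theta_j+C\omega^2 .
\]
Since $\overline\psi_S\ge\ell_j+\omega\Theta_j$, we conclude from \eqref{frame} and \eqref{theta} that
\[
\cF[\overline\psi_S]-\cP[\overline\psi_S]\le\omega\,(\cK\vartheta)\circ\bb_j^{-1}+C\omega^2<0 .
\]
The second inequality in \eqref{barriers} is proved in the same way with the signs reversed. One uses $\Phi_0(t)\ge\min_{i\in\mathsf r}t_i$ and $t^k_i\ge\gamma$ for distinct $i,k\in\mathsf r$.

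\smallskip\noindent\emph{Step 2: the fixed point.} Let $h=u|_\Sph$. On $\Sph$ we have $\Delta u=\Delta_\Sph h+2nh$ and $Du=\nabla h+2hy$. By the last expression in \eqref{red}, each $t_k[\psi]$ is a positive multiple of $\Delta_\Sph h$ plus first order terms. So, for frozen $z$ and $g$, the equation $\cF=\cP$ can be solved for the Laplacian:
\begin{equation}\label{semi}
\Delta_\Sph h=\mathcal H(y,h,\nabla h;z,g).
\end{equation}
Here $\mathcal H$ is continuous, locally Lipschitz in its first three arguments, and of linear growth in $(h,\nabla h)$. By \eqref{barriers}, the functions $\overline\psi_S\circ q$ are strict supersolutions of \eqref{semi} on all of $\Sph$, and the $\underline\psi_{\mathsf r}\circ q$ are strict subsolutions.

Let $X$ be the Banach space of basic $C^1$ functions. Given $h=\psi\circ q\in X$ and $z\in(\R^m)^\cJ$, first replace each $z_j$ by its projection on $Z_j$. Then let $\hat\psi=\max\{\underline\psi,\min\{\psi,\overline\psi\}\}$ and $\hat h=\hat\psi\circ q$, and compute $g_j$ and $\cM_j$ from $\hat\psi$. By \eqref{ext}, these $g_j$ are admissible in Step 1. Define
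\[
h^+=(1-\Delta_\Sph)^{-1}\big(\hat h-\mathcal H(y,\hat h,\nabla h;z,g)\big),\qquad z_j^+=\proj_{Z_j}(z_j-G_j\cM_j).
\]

We check that $h^+$ is basic. The gradient enters $\mathcal H$ only through the products $\nabla h\cdot P(v)y$, and these are basic. Moreover, $\Delta_\Sph(\psi\circ q)=2n(\cD\psi-x\cdot D\psi)\circ q$. So $\Delta_\Sph$ preserves the space of polynomials in $q$ of degree at most any given number. By density, its resolvent preserves continuous basic functions.

By the $W^{2,p}$ estimates, $(h,z)\mapsto(h^+,z^+)$ is a continuous compact map of $X\times(\R^m)^\cJ$. Suppose that $(h,z)=\theta(h^+,z^+)$ with $0\le\theta\le1$. Then $h\in C^2$. Evaluating the equation at the extrema of $h$ bounds $\|h\|_\infty$. The $W^{2,p}$ estimate and interpolation then bound $\|h\|_{C^1}$, uniformly in $\theta$. These bounds may depend on $n$, which is harmless. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} gives a fixed point, and it satisfies
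\[
\Delta_\Sph h=\mathcal H(y,\hat h,\nabla h;z,g)+h-\hat h .
\]

Suppose that $h-\overline\psi\circ q$ has a positive maximum. Choose $S$ with $\overline\psi=\overline\psi_S$ at the maximum point. Then $h-\overline\psi_S\circ q$ also has a maximum there, and $\hat h=\overline\psi_S\circ q$ at that point. This contradicts the strict supersolution property. In the same way $h\ge\underline\psi\circ q$. Hence $\hat h=h$, and the proposition follows.
\end{proof}

\subsection{Asymptotic analysis}

Let $\psi$ and $z$ be as in Proposition~\ref{prop:pen}. Fix $j$, and write $w=w_j$, $g=g_j$, $\cM=\cM_j$. All estimates below take place in the fixed dimension $m$. The first one says that $w$ solves a linear equation wherever its first jet is small.

\begin{lemma}\label{lem:lin}
In $B_{\tau+2\kappa}$ we have
\begin{equation}\label{ineq}
|\cD w|\le C(|w|+|Dw|+\chi|g|).
\end{equation}
There is $\epsilon_0>0$, depending only on the configuration, such that for large $N$
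\[
\cK w=-2\chi g\qquad\text{and}\qquad|t[\psi]\circ\bb_j-t^j|_\infty\le\gamma/4
\]
at every point of $B_{\tau+2\kappa}$ where $|w|+|Dw|\le\epsilon_0$.
\end{lemma}

\begin{proof}
Let $\varphi=\psi-\ell_j$. Its first jet at $\bb_j(x)$ is comparable to that of $w$ at $x$, and
\[
t_k[\psi]-t^j_k=\cL_k\varphi=\alpha_k\cD\varphi+O(|\varphi|+|D\varphi|),\qquad c\le\alpha_k\le C .
\]
Since $\Phi(t^j)=0$, the number $\cF[\psi]$ is a convex combination of the $\cL_k\varphi$. By (iv), it equals $2\chi(w-g)$. Therefore $\cD\varphi$, and with it every $\cL_k\varphi$, is bounded by $C(|w|+|Dw|+\chi|g|)$. Taking $k=j$ and using \eqref{frame} gives \eqref{ineq}. When this bound is at most $\gamma/4$, \eqref{Phi} gives $\cF[\psi]\circ\bb_j=\cL w$.
\end{proof}

\begin{lemma}[Comparison]\label{lem:comp}
Let $\Omega\Subset B_{\tau+2\kappa}$ be open, and let $\phi\in C^2(\overline\Omega)$ satisfy $|\phi|+|D\phi|\le\epsilon_0/2$ and $\cK\phi\le-2\chi|g|$. Let $\tilde w$ be $w$ or $-w$. If $\tilde w\le\phi$ on $\partial\Omega$ and $\tilde w\le\phi+b^2\epsilon_0/20$ in $\Omega$, then $\tilde w\le\phi$ in $\Omega$.
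\end{lemma}

\begin{proof}
Otherwise $\phi+t\vartheta$ touches $\tilde w$ from above at an interior point, for some $0<t\le\epsilon_0/10$. At that point $|w|+|Dw|\le\epsilon_0$. Lemma~\ref{lem:lin} and \eqref{theta} give $-2\chi|g|\le\cK\tilde w\le\cK\phi+t\cK\vartheta<-2\chi|g|$, which is absurd.
\end{proof}

\begin{lemma}[Tails]\label{lem:tails}
There are $a,A,c_0>0$, depending only on the configuration, such that the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item In $B_{R+\sigma}$, \ $|w|\le\sum_{k\in W_j}e^{aN(\nu_k\cdot x-\tau_k+\sigma/2)}+e^{-c_0N}$.
\item If $x\in B_{\tau+\kappa/2}$ and $\nu_k\cdot x\ge\tau_k-\kappa$, then $s_kw(x)\ge-2e^{-c_0N}$.
\item $\int_{\partial B_R}|w|\ge e^{-5AN\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix finitely many half-spaces $\{\nu\cdot x<\tau+\kappa\}$, $|\nu|=1$, whose intersection is compactly contained in $B_{\tau+2\kappa}$. Let $\Omega^\pm$ be the intersection of these with the half-spaces $\{\nu_k\cdot x<\tau_k\}$ for which $s_k=\pm1$. By (ii), $\pm w\le C\omega$ on $\overline{\Omega^\pm}$.

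Let $a=\tau/4$ and
\[
\beta(t)=\frac{\epsilon_1}{aN}\log(1+e^{aNt}),
\]
with $\epsilon_1\in(0,1)$ to be fixed. Then $0<\beta'<\epsilon_1$, $0<\beta''\le aN\beta'$ and $\beta\le2(t_++1/(aN))\beta'$. To each half-space $\{\nu\cdot x<\tau'\}$ defining $\Omega^\pm$ we attach the function $\beta_\nu=\beta(\nu\cdot x-\tau'+\sigma/2)$. In $\Omega^\pm$,
\[
\cK\beta_\nu\le\Big(a+\sigma+\frac2{aN}-\nu\cdot x\Big)\beta' .
\]
This is negative where $\nu\cdot x\ge\tau/2$, and at most $Ce^{-aN\tau/4}$ elsewhere. Choose $c_0>0$ with $2c_0<\min\{c_1,a\kappa/4\}$, and set
\[
\phi=\sum\beta_\nu+e^{-2c_0N}\vartheta .
\]
By \eqref{theta} and \eqref{ext}, $\cK\phi\le-2\chi|g|$ for large $N$. Fix $\epsilon_1$ so that $|\phi|+|D\phi|\le\epsilon_0/2$. On $\partial\Omega^\pm$ we have $\phi\ge\epsilon_1\sigma/2\ge C\omega$, once $\omega$ is small. Lemma~\ref{lem:comp} gives $\pm w\le\phi$, and hence
\[
\pm w\le\sum_{k:\,s_k=\pm1}e^{aN(\nu_k\cdot x-\tau_k+\sigma/2)}+e^{-c_0N}\quad\text{in }\Omega^\pm\cap B_{\tau+\kappa/2}.
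\]
This proves (a). In view of (iii), it also proves (b).

For (c), take $k$ with $\tau_k=R+\sigma$, and put $x_0=(\tau_k+2\sigma)\nu_k$. By (ii) and (iii), $s_kw\ge c\sigma$ in $\overline B_\sigma(x_0)$. By (b), $s_kw\ge-2e^{-c_0N}$ in $\overline B_{6\sigma}(x_0)$. In the annulus $\sigma<|x-x_0|<6\sigma$, where $\chi=0$, consider
\[
\phi=e^{-AN|x-x_0|}-e^{-5AN\sigma}\vartheta,\qquad A=\frac2{1-(\tau+2\kappa)^2}.
\]
There
\[
\cK e^{-AN|x-x_0|}\ge\big(2AN-Am/\sigma-AN\big)e^{-AN|x-x_0|}>0,
\]
so $\cK\phi>0$. The $C^1$ norm of $\phi$ is $o(1)$. If $6A\sigma<c_0$, then $\phi\le s_kw$ on both boundary spheres for large $N$. Lemma~\ref{lem:comp}, applied to $-s_kw$ and $-\phi$, gives $s_kw\ge\phi$ in the annulus. In particular $s_kw\ge\frac12e^{-4AN\sigma}$ in $B_\sigma(R\nu_k)$, and (c) follows.
\end{proof}

\begin{lemma}\label{lem:moment}
There is a probability vector $(\lambda_k)_{k\in W_j}$, supported on the indices with $\tau_k\le\min_i\tau_i+C\sigma$, such that
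\[
\frac{\cM}{\int_{\partial B_R}|w|}=\sum_k\lambda_ks_k\nu_k+O(\sqrt\sigma).
\]
\end{lemma}

\begin{proof}
Let $C_1=1+6A/a$, and consider the caps
\[
\Sigma_k=\{x\in\partial B_R:\nu_k\cdot x\ge\tau_k-C_1\sigma\}.
\]
They are disjoint by (iii). The cap $\Sigma_k$ is empty unless $\tau_k\le R+C_1\sigma$, and $x/|x|=\nu_k+O(\sqrt\sigma)$ on it. Off the caps, Lemma~\ref{lem:tails}(a) gives $|w|\le Ce^{-6AN\sigma}$. On $\Sigma_k$, part (b) gives $w=s_k|w|+O(e^{-c_0N})$. By part (c), both errors are $o(1)$ times $\int_{\partial B_R}|w|$. Take $\lambda_k$ proportional to $\int_{\Sigma_k}|w|$.
\end{proof}

\subsection{Removing the penalization}

We now use the balancing condition.

\begin{proposition}\label{prop:zero}
The sets $Z_j$ and the maps $G_j$ can be chosen so that the solution in Proposition~\ref{prop:pen} has $\cM_j=0$ for all $j$.
\end{proposition}

\begin{proof}
Fix $j$, write $z=z_j$, and let $\nu_k^0$ be the value of $\nu_k$ at $z=0$. Since $(E_v)^v$ is constant, (B3) gives a probability vector $(\theta_k)_{k\in W_j}$ with positive entries and
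\[
\sum\theta_ks_k\nu_k^0=0 .
\]
The functions $\nu_k^0\cdot x-\tau$ are independent. Therefore $\mu\coloneqq\sum\theta_ks_k\ne0$, and the relation above is, up to a factor, the only linear relation among the $\nu^0_k$.

Let $V$ be the span of the $\nu_k^0$. We denote components in $V$ and $V^\perp$ by one and two primes. There is a unique linear map $\Gamma\colon V\to V$ with
\[
s_k\nu_k^0\cdot\Gamma z'=\nu_k^0\cdot z'-\sum_i\theta_i\nu_i^0\cdot z'\quad\text{for all }k,
\]
because the right-hand sides have $\theta$-average zero. If all $\nu_k^0\cdot z'$ equal the same number $t$, then $\mu t=0$, and so $z'=0$. Hence $\Gamma$ is invertible, and
\begin{equation}\label{coerc}
\max_k\nu_k^0\cdot z'-\sum_i\theta_i\nu_i^0\cdot z'\ge c|z'| .
\end{equation}
We choose
\[
Z_j=\{|z'|\le\eta,\ |z''|\le\eta\},\qquad G_j\cM=\Gamma^{T}\cM'-\mu\cM'' .
\]

The affine function $(\nu_k^0\cdot x-\tau)^z$ has gradient $\nu_k^0-\tau z+O(\eta^2)$, and $\nu_k$ is its direction. Also,
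\[
\frac{\tau_k}{\sqrt{1-\tau_k^2}}=\frac{\tau-\nu_k^0\cdot z}{\sqrt{(1-|z|^2)(1-\tau^2)}} .
\]
Take $\sigma\le\eta^4$. By Lemma~\ref{lem:moment}, a positive multiple $\mathfrak m$ of $\cM$ has the form
\begin{equation}\label{mform}
\mathfrak m=\sum_k\lambda_ks_k(\nu_k^0-\tau z)+O(\eta^2),
\end{equation}
where $\lambda$ is a probability vector supported on the indices with $\nu_k^0\cdot z'\ge\max_i\nu_i^0\cdot z'-C\sigma$.

If $|z'|=\eta$, the fixed point relation implies $\cM'\cdot\Gamma z'\le0$. But \eqref{coerc} and \eqref{mform} give $\mathfrak m'\cdot\Gamma z'\ge c\eta-C\eta^2>0$. So $|z'|<\eta$, and the fixed point relation gives $\cM'=0$.

It follows that $\sum\lambda_ks_k\nu_k^0=O(\eta)$, whence $\lambda=\theta+O(\eta)$. Therefore $\mathfrak m''=-\tau\mu z''+O(\eta^2)$. If $|z''|=\eta$, the fixed point relation implies $\mu\,\cM''\cdot z''\ge0$, whereas $\mu\,\mathfrak m''\cdot z''=-\tau\mu^2\eta^2+O(\eta^3)<0$. So $|z''|<\eta$ and $\cM''=0$.
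\end{proof}

\begin{proposition}\label{prop:sol}
For every sufficiently large multiple $n$ of $2^m$, there is a choice of the $z_j$ such that the operator \eqref{defF} has a solution $u\in C^\infty(\R^n\setminus\{0\})$ of $F(D^2u)=0$ with a profile $\psi$. This solution is not a quadratic form, and $\cD\psi\not\equiv0$.
\end{proposition}

\begin{proof}
Take $\psi$ and $z$ from Proposition~\ref{prop:zero}, and fix $j$. By Lemma~\ref{lem:tails}(a), $w$ is exponentially small in $N$ on $B_{R+\sigma/4}$. After a dilation by the factor $N$, \eqref{ineq} is a uniformly elliptic inequality with bounded coefficients. The interior gradient estimate therefore gives
\[
\sup_{B_R}|Dw|\le CN\sup_{B_{R+\sigma/4}}(|w|+\chi|g|)=o(1).
\]
By Lemma~\ref{lem:lin}, $\cK w=-2\chi g$ in $B_R$.

Let $w_{(l)}$ and $g_{(l)}$ be the components of degree $l$ in spherical harmonics. Each $g_{(l)}$ is a smooth solution of $\cL g_{(l)}=0$ in $\overline B_R$, and $\cK$ commutes with rotations. Thus $\cK(w_{(l)}-g_{(l)})=0$ in $B_R$. On $\partial B_R$ we have $w_{(l)}=g_{(l)}$. For $l\ne1$ this is the definition of $g$; for $l=1$ both sides vanish, because $\cM=0$. By \eqref{theta}, $\cK$ obeys the maximum principle. Hence $w=g$ in $B_{3b}$. This holds for every $j$, so $\cP[\psi]=0$ and $\cF[\psi]=0$.

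Now $u|_\Sph$ solves \eqref{semi} without penalization, an equation with a smooth nonlinearity. So $u$ is smooth away from the origin, and $F(D^2u)=0$ there.

If $u$ were quadratic, $t[\psi]$ would be constant. But at $v_j'$ it is within $\gamma/4$ of $t^j$, and $|t^j-t^k|_\infty\ge\gamma$ for $j\ne k$.

Finally, suppose that $\cD\psi\equiv0$. The equation $\cL w=0$ in $B_R$ then says that $\varphi=\psi-\ell_j$ satisfies $\varphi=(x-v_j')\cdot D\varphi$ in the convex set $\bb_j(B_R)$. Being smooth, $\varphi$ is affine there and vanishes at $v_j'$. So $w$ is linear in $B_R$. As $\cM=0$, it vanishes, which contradicts Lemma~\ref{lem:tails}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $F$ and $u$ from Proposition~\ref{prop:sol}. The function $u$ is homogeneous of degree two and smooth on $\Sph$, so it is $C^{1,1}$. It is not a quadratic form, so it is not twice differentiable at the origin.

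Suppose that $\phi\in C^2$ touches $u$ from above at the origin, and let $M=D^2\phi(0)$. By homogeneity, $u\le\frac12My\cdot y$. For some $t\ge0$, the form $\frac12(M-tI)y\cdot y$ touches $u$ from above at a point of $\Sph$. Thus $F(M)\ge F(M-tI)\ge0$. The argument from below is the same, so $u$ is a viscosity solution in $\R^n$.

To obtain $F(0)=0$, pick $M_0$ with $F(M_0)=0$. Replace $F$ by $F(M_0+\cdot)$ and $u$ by $u-\frac12M_0y\cdot y$.
\end{proof}

\section{Failure of $C^{1,1}$ regularity}\label{sec:C11}

Let $F$, $u_0$ and $\psi$ be given by Proposition~\ref{prop:sol}, with $\delta/2$ in place of $\delta$. We take $n>4(m+2)$ divisible by $2^{m+1}$, and we take $P_1,\dots,P_m$ to be the first $m$ matrices of a system $P_1,\dots,P_{m+1}$. Write $P=P_{m+1}$. By \eqref{defF},
\begin{equation}\label{inv}
F(M+tP)=F(M)\quad\text{for all }t\in\R .
\end{equation}
In this section $q$, $\BB$ and the word basic refer to the larger system. The profile of $u_0$ is $\psi$, regarded as independent of $x_{m+1}$. Choose concentric open balls $\mathcal O\Subset\mathcal O'\Subset\BB$ with $\cD\psi\ne0$ on $\overline{\mathcal O'}$. Let $X^k$ be the space of basic functions of class $C^{k,1/2}$ on $\Sph$.

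\subsection{Lowering the homogeneity}

For $h\in X^3$, let $\mathsf Lh$ be the restriction to $\Sph$ of $\Tr\big(DF(D^2u_0)\,D^2(|y|^2h(y/|y|))\big)$.

\begin{lemma}\label{lem:onto}
There is a finite-dimensional space $Y\subset C^\infty_c(\mathcal O)$ such that $(h,f)\mapsto\mathsf Lh-f\circ q$ maps $X^3\times Y$ onto $X^1$, with finite-dimensional kernel.
\end{lemma}

\begin{proof}
By \eqref{red}, $\mathsf L$ acts on basic functions as $a\Delta_\Sph$ plus a first order operator with smooth coefficients, where $a>0$ is smooth and basic. Let $\mathcal X$ be the closure of the basic functions in $L^2(\Sph)$. On $\mathcal X$, the operator $\mathsf L(1-\Delta_\Sph)^{-1}$ is a compact perturbation of multiplication by $-a$. So it is Fredholm.

Let $\varphi\in\mathcal X$ be orthogonal to its range and to $f\circ q$ for all $f\in C_c^\infty(\mathcal O)$. On profiles, $\mathsf L$ is an elliptic operator with smooth coefficients in $\BB$. The push-forward under $q$ of the measure $\varphi\,dy$ solves the adjoint equation in $\BB$ in the sense of distributions. It is therefore smooth, and it vanishes in $\mathcal O$. A solution of a second order elliptic equation with smooth real coefficients that vanishes on an open subset of a connected domain vanishes identically \cite{A}. Since $\varphi$ is a function of $q$ and $\{|q|=1\}$ is a null set, $\varphi=0$.

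Hence finitely many functions $f\circ q$ span a complement of the range. Elliptic regularity on $\Sph$ gives the statement in H\"older spaces.
\end{proof}

For small $\epsilon>0$ and $h\in X^3$, set
\[
u(y)=|y|^{2-\epsilon^2}\big(\epsilon^{-1}q_{m+1}+h\big)(y/|y|).
\]
On $\Sph$ we have $D^2u=2\epsilon^{-1}P+W$, where $W$ is polynomial in $\epsilon$ and affine in $h$. At $\epsilon=0$, $W$ is the Hessian of the two-homogeneous extension of $h$. Put
\[
\rho=1+\frac\epsilon{2n}\Tr(PW),\qquad\widehat M=\frac{D^2u}\rho\quad\text{on }\Sph .
\]
Then $\Tr(P\widehat M)=2n/\epsilon$, and $F(\widehat M)=F(W/\rho)$ by \eqref{inv}.

Let $\mathcal V$ be the span of $P_0\coloneqq I$ and $P_1,\dots,P_{m+1}$. Where $|q(y)|<|y|^2$ we can write $u=\Psi(|y|^2,q(y))$, and so
\begin{equation}\label{split}
\widehat M-\widehat K\in\mathcal V,\qquad\widehat K\coloneqq\frac4\rho\sum_{i,k=0}^{m+1}\Psi_{ik}\,P_iy\otimes P_ky .
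\end{equation}
By \eqref{triple}, the traces of $D^2u$ against elements of $\mathcal V$ are basic. Thus
\[
(\epsilon,h,f)\longmapsto F(W/\rho)-f\circ q
\]
is a smooth map from a neighborhood of $(0,u_0|_\Sph,0)$ in $\R\times X^3\times Y$ to $X^1$. It vanishes at that point. By Lemma~\ref{lem:onto} and the implicit function theorem, for all small $\epsilon>0$ there are $h=u_0|_\Sph+O(\epsilon)$ in $X^3$ and $f=O(\epsilon)$ in $Y$ with
\begin{equation}\label{approx}
F(\widehat M)=f\circ q\quad\text{on }\Sph .
\end{equation}

\subsection{Absorbing the error}

The next lemma shows that the error in \eqref{approx} is a Lipschitz function of the Hessian, with a small constant. Constants may now depend on $n$, but not on $\epsilon$.

\begin{lemma}\label{lem:read}
For small $\epsilon$, all $y,y'\in\Sph$ and all $t\in\R$,
\[
|f(q(y))-f(q(y'))|\le C\epsilon\,\|\widehat M(y)-\widehat M(y')+tP\|_1 .
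\]
\end{lemma}

\begin{proof}
Nonzero elements of $\mathcal V$ have rank at least $n/2>2(m+2)$. By compactness,
\begin{equation}\label{rank}
\|K\|_1\le C\operatorname{dist}(K,\mathcal V)\quad\text{whenever }\operatorname{rank}K\le2(m+2).
\end{equation}
The matrices $\widehat K$ have rank at most $m+2$. By \eqref{triple}, the vector
\[
\Xi_\epsilon=\frac1{2n}\big(\Tr(P_i\widehat K)\big)_{i=0}^{m+1}
\]
is a function of $x=q(y)\in\BB$. Let $\Xi_0$ be the same vector for the last term of \eqref{hess}, with $u=u_0$. The proof of Lemma~\ref{lem:red} shows that
\[
\Xi_0(x)=\cD\psi(x)\,(1,-x).
\]

As $\epsilon\to0$, we have $\Xi_\epsilon\to\Xi_0$ uniformly in $\BB$. This follows from \eqref{rank}, since $W/\rho\to D^2u_0$ uniformly. By \eqref{split} and the convergence of $h$ in $X^3$, the convergence also holds in $C^1(\overline{\mathcal O'})$.

On $\overline{\mathcal O'}$ the map $\Xi_0$ has a smooth left inverse, given by division by the first component. For the same reason, $\Xi_0(\mathcal O)$ is at positive distance from $\Xi_0(\BB\setminus\mathcal O')$. Therefore, for small $\epsilon$,
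\[
|x-x'|\le C|\Xi_\epsilon(x)-\Xi_\epsilon(x')|\quad\text{for }x\in\mathcal O,\ x'\in\BB .
\]
If $x=q(y)$ and $x'=q(y')$, then by \eqref{split} and \eqref{rank} the right-hand side is at most $C\|\widehat M(y)-\widehat M(y')+tP\|_1$. The function $f$ is supported in $\mathcal O$ and has Lipschitz constant $O(\epsilon)$. This proves the lemma when $x,x'\in\BB$, and the general case follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The Hessians of $u$ in $\R^n\setminus\{0\}$ lie in the cone $\mathcal C=\{t\widehat M(y):t>0,\ y\in\Sph\}$. We claim that, for small $\epsilon$,
\begin{equation}\label{cone}
|\Tr(M-M')|\le\delta\|M-M'\|_1\quad\text{for all }M,M'\in\mathcal C .
\end{equation}
It suffices to consider $Z=\widehat M(y)-t\widehat M(y')$. Write $\widehat M=2\epsilon^{-1}P+M_1$, where $\Tr(PM_1)=0$ and $\|M_1\|_1\le C$. Then $\Tr(PZ)=2n(1-t)/\epsilon$, so $|1-t|\le\epsilon\|Z\|_1$. The matrix
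\[
Z_1=Z-(1-t)M_1(y')=\widehat M(y)-\widehat M(y')+2(1-t)\epsilon^{-1}P
\]
therefore satisfies $\|Z-Z_1\|_1\le C\epsilon\|Z\|_1$. By \eqref{near}, \eqref{inv}, \eqref{approx} and Lemma~\ref{lem:read},
\[
|\Tr Z_1|\le\frac\delta2\|Z_1\|_1+|f(q(y))-f(q(y'))|\le\Big(\frac\delta2+C\epsilon\Big)\|Z_1\|_1 .
\]
This proves \eqref{cone}. Now define
\[
\widetilde F(M)=\Tr M-\inf_{M'\in\mathcal C}\big(\Tr M'+\delta\|M-M'\|_1\big).
\]
By \eqref{cone}, $\widetilde F$ is finite and vanishes on $\mathcal C$. It satisfies \eqref{near}, and it is positively one-homogeneous because $\mathcal C$ is a cone. So $\widetilde F(D^2u)=0$ away from the origin.

For small $\epsilon$, the function $u$ is even and changes sign. It is homogeneous of degree $2-\epsilon^2\in(1,2)$, so no $C^2$ function touches it at the origin. Hence $u$ is a viscosity solution in $\R^n$, and the theorem follows with $\alpha=1-\epsilon^2$.
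\end{proof}

\appendix

\section{The extension estimate}\label{appA}

Let $Y_l$ be a spherical harmonic of degree $l$ on the unit sphere of $\R^m$. On homogeneous polynomials of degree $k$, the operator $\cL$ acts as $\frac1N\Delta-(k-1)(1+k/N)$. Hence $\phi_l(|x|)Y_l(x/|x|)$ solves $\cL g=0$ in $\BB$, where
\[
\phi_l(t)=\sum_{i\ge0}a_it^{l+2i},\qquad a_0=1,\qquad\frac{a_{i+1}}{a_i}=\frac{(l+2i-1)(N+l+2i)}{(2i+2)(2l+2i+m)} .
\]
For $h\in C(\partial B_R)$, let $h_l$ be the component of degree $l$ of $h(R\,\cdot)$, and define
\[
\mathcal E_Rh(x)=\sum_{l\ne1}\frac{\phi_l(|x|)}{\phi_l(R)}\,h_l(x/|x|).
\]

\begin{lemma}\label{lem:ext}
Let $10b\le R<1$. For $N\ge N_0(m,b)$, the series defines a smooth solution of $\cL g=0$ in $B_{3b}$. It depends continuously on $R$ and $h(R\,\cdot)$, and it satisfies \eqref{ext}.
\end{lemma}

\begin{proof}
For $l\ne1$ we have $|a_{i+1}/a_i|\ge N/(2(m+4)(i+1))$. So the numbers $e_i=|a_i|R^{l+2i}$ satisfy $e_{i+1}\ge2e_i$ for $i<i_0\coloneqq\lfloor25b^2N/(m+4)\rfloor$. If $l\ge2$, all $a_i$ are positive. If $l=0$, all but $a_0$ are negative. In both cases $|\phi_l(R)|\ge\frac13\sum e_i$. For $t\le R/2$,
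\[
|\phi_l(t)|\le2^{-l}\sum4^{-i}e_i\le2^{-l}\big(2^{1-i_0}+4^{-i_0}\big)\sum e_i\le9\cdot2^{-l-i_0}|\phi_l(R)| .
\]
Since $|h_l|\le C(m)(1+l)^m\sup|h|$, summing over $l$ gives uniform convergence and \eqref{ext}. Smoothness follows from interior estimates for $\cL$.
\end{proof}

\section{Almost disjoint sets}\label{appB}

\begin{lemma}\label{lem:code}
Let $T\in\mathbb N$, $L=64(T+4)$ and $\#I_0=4J$. For large $J$ there are a set $I_1$ with $\#I_1\le5L\sqrt J$ and $L$-element subsets $\Pi(p)\subset I_1$, $p\in\{\pm1\}^{I_0}$, that satisfy \eqref{code}.
\end{lemma}

\begin{proof}
A Hamming ball of radius $T+4$ has at most $(4J+1)^{T+4}$ points. So we can color $\{\pm1\}^{I_0}$ greedily with that many colors, in such a way that distinct points at distance at most $T+4$ receive different colors.

Choose a prime $Q$ with $\sqrt{4J+1}\le Q\le5\sqrt J$; for large $J$ we have $Q>L$. There are $Q^{2(T+4)}$ polynomials over $\mathbb F_Q$ of degree less than $2(T+4)$. We may therefore use distinct polynomials as colors. Let $\mathfrak p_p$ be the color of $p$, and set
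\[
I_1=\{1,\dots,L\}\times\mathbb F_Q,\qquad\Pi(p)=\{(i,\mathfrak p_p(i)):1\le i\le L\}.
\]
Two distinct polynomials of this kind agree at fewer than $2(T+4)=L/32$ points.
\end{proof}

\end{document}
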